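\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ten}{\otimes}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\al}{\alpha}
\newcommand{\si}{\sigma}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{remark}
\newtheorem{rem}[lemma]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Bounded perturbations and coadjoint orbits]{Bounded perturbations of unitary representations and coadjoint orbits}
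\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Haagerup and R{\o}rdam showed that, in infinite multiplicity, the Heisenberg relation is a bounded perturbation of a commuting pair. We determine for every Lie group when the generators of two unitary representations of infinite multiplicity differ by bounded operators. The complete invariant is a subset of the dual of the Lie algebra, taken up to finite Hausdorff distance. For exponential solvable groups it is the union of the coadjoint orbits given by the orbit method. For nilpotent groups we deduce that Kirillov's correspondence is bi-Lipschitz, from the Hausdorff distance of orbits to the Haagerup--R{\o}rdam distance of representations.
\end{abstract}
\maketitle

\section{Introduction}
Two self-adjoint operators with $[P,Q]=-i\theta I$, $\theta\ne0$, cannot both be bounded. Nevertheless a bounded perturbation is enough to change $\theta$. This was discovered by Haagerup and R{\o}rdam \cite{HR}, and extended to noncommutative Euclidean spaces by Gao \cite[Theorem 3.2]{Gao}. The relations below are understood in Weyl form.

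\begin{theorem*}[Haagerup--R{\o}rdam, Gao]
Let $\theta,\theta'$ be real skew-symmetric $d\times d$ matrices, with $\theta$ nonsingular. For every representation of $[P_j,P_k]=-i\theta_{jk}I$ of infinite multiplicity there is a representation of $[P'_j,P'_k]=-i\theta'_{jk}I$ on the same space with
\[\|P_j-P'_j\|\le 9(d-1)\max_k|\theta_{jk}-\theta'_{jk}|^{\frac12}.\]
\end{theorem*}

In finite multiplicity there is an index obstruction \cite{HR,Gao}. Gerhold and Shalit \cite{GS} reproved the theorem by dilation theory and improved its dependence on $d$. Related distances between $C^*$-algebras with given generators are studied in \cite{KP,GPSS}.

The Heisenberg relations describe representations of two-step nilpotent Lie algebras, and the known proofs use that the commutators are scalars. In this paper we solve the perturbation problem for an arbitrary Lie algebra, where the commutators are themselves unbounded.

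Let $G$ be a connected Lie group of dimension $n$. Fix an inner product on its Lie algebra $\g$, scaled so that $|[X,Y]|\le|X||Y|$. Representations are unitary, strongly continuous, and act on nonzero separable Hilbert spaces. Write $\pi^\infty=\pi\ten1$ on $\cH_\pi\ten\ell_2$, and define the Haagerup--R{\o}rdam distance
\[\rho(\pi,\si)=\inf_U\sup_{|X|\le1}\|U\,d\pi^\infty(X)\,U^*-d\si^\infty(X)\|.\]
The infimum is over unitaries $U:\cH_\pi\ten\ell_2\to\cH_\si\ten\ell_2$. The norm is $\infty$ unless the two generators have the same domain and a bounded difference.

We now define the invariant. For $\ell\in\g^*$ let $\Omega_\ell$ be the skew-symmetric operator on $\g$ with $\lan\Omega_\ell X,Y\ran=\ell([X,Y])$. For $r\ge1$ set
\[|X|_{\ell,r}=|(r^4-\Omega_\ell^2)^{\frac14}X|.\]
A unit vector $v\in\cH_\pi$ is \emph{$K$-localized at $(\ell,r)$} if
\[\|\pi(e^X)v-e^{i\ell(X)}v\|\le K|X|_{\ell,r},\qquad X\in\g.\]
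So $v$ is an approximate joint eigenvector, as accurate as the uncertainty principle and the resolution $r$ allow. We will fix two constants $K_0,r_0$ depending only on $n$, and put
\[S(\pi)=\{\ell\in\g^*:\ \text{some vector of $\pi$ is $K_0$-localized at }(\ell,r_0)\}.\]
Larger constants give a set at finite Hausdorff distance from this one (Proposition \ref{descent}). Let $d_H$ be the Euclidean Hausdorff distance in $\g^*$. Our main result is the following.

\begin{theorem}\label{main}
There is a constant $C$, depending only on $\dim G$, such that for all representations $\pi,\si$ of $G$,
\[C^{-1}\big(1+d_H(S(\pi),S(\si))\big)\le 1+\rho(\pi,\si)\le C\big(1+d_H(S(\pi),S(\si))\big).\]
In particular, $\pi^\infty$ is equivalent to a bounded perturbation of $\si^\infty$ if and only if $S(\pi)$ and $S(\si)$ are at finite Hausdorff distance.
\end{theorem}

Suppose that $G$ is exponential, that is, $\exp:\g\to G$ is a diffeomorphism. Then its irreducible representations correspond to its coadjoint orbits \cite{Kir,Ber}. Let $\cO(\pi)$ be the union of the orbits of the irreducible representations weakly contained in $\pi$.

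\begin{theorem}\label{exp}
If $G$ is exponential, then $d_H(S(\pi),\cO(\pi))\le C$ for every $\pi$, where $C$ depends only on $\dim G$. Hence Theorem \ref{main} holds with $\cO$ in place of $S$.
\end{theorem}

For nilpotent groups the additive constant can be removed. Let $G$ be simply connected and nilpotent of step $s$, and let $X_1,\dots,X_d$ generate $\g$. Define $\rho_0$ like $\rho$, with the supremum taken only over $X_1,\dots,X_d$. Let $d_0$ be the Hausdorff distance for the metric
\[(\ell,\ell')\mapsto\max_w|(\ell-\ell')(X_w)|^{\frac1{|w|}},\]
where $X_w$ runs over the iterated brackets of the generators, of length $1\le|w|\le s$.

\begin{theorem}\label{nil}
There is a constant $C$, depending only on $d$ and $s$, such that for all representations $\pi,\si$ of $G$,
\[C^{-1}d_0(\cO(\pi),\cO(\si))\le\rho_0(\pi,\si)\le C\,d_0(\cO(\pi),\cO(\si)).\]
\end{theorem}

For $s=2$ this contains the theorem of Haagerup--R{\o}rdam and Gao, up to the value of the constant, and it explains the exponent $\frac12$. In higher step the answer is less expected. For $[P,Q]=-iI$ in infinite multiplicity, $(P,Q^3+Q)$ is equivalent to a bounded perturbation of $(P,Q^3)$, whereas $(P,2Q^2)$ is not equivalent to a bounded perturbation of $(P,Q^2)$; see Remark \ref{examples}.

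The orbit correspondence was proved to be a homeomorphism by Brown \cite{Br} for nilpotent groups, and by Leptin and Ludwig \cite{LL} for exponential groups. Theorems \ref{exp} and \ref{nil} are metric counterparts of these results, which we do not use. The topology compares orbits on compact sets, while the norm of a perturbation compares them uniformly up to infinity. The closest quantitative results known to us are those of Helffer and Nourrigat \cite{HN}, which relate the bottom of the spectrum of a sub-Laplacian to the distance from the orbit to the origin.

The set $S(\pi)$ is in the spirit of Howe's wave front set \cite{Ho2}, but it records positions up to a bounded error rather than directions at infinity. Localized vectors are a basic tool of Nelson and Venkatesh \cite{NV}, with an anisotropic refinement in \cite{Ne}. We use a version that is uniform over all of $\g^*$. Our model is Howe's orbit method for compact $p$-adic groups \cite{Ho1}, with a small ball of $G$ replacing a compact open subgroup.

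The proof of Theorem \ref{main} starts from one observation. On a ball of the norm $|\cdot|_{\ell,r}$, the operators $e^{-i\ell(X)}\pi(e^X)$ multiply almost like Weyl operators with parameter $\Omega_\ell$, with errors that do not grow with $\ell$. This lets us find localized vectors by refining the resolution step by step. Two vectors localized at the same point give a Hilbert--Schmidt operator which almost intertwines $\pi$ and $\si$. A separation argument assembles these operators into an isometry. Finally, isometries in both directions give a unitary, as in \cite{KP,GPSS,GS}.

The paper is organized as follows. Section 2 constructs localized vectors, and Section 3 the Hilbert--Schmidt intertwiners. Theorem \ref{main} is proved in Section 4. Section 5 computes $S(\pi)$ for induced representations and proves Theorems \ref{exp} and \ref{nil}. The Appendix collects two standard tools.

\section{Localized vectors and approximate Weyl relations}
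The letters $C,c$ denote positive constants depending only on $n$, and subscripts indicate further dependence. We fix $r_0$ in the proof of Theorem \ref{onesided}. Until then it is any sufficiently large number, and the constants do not depend on it.

For $T\in B(\cH_\pi,\cH_\si)$ write
\[\al_g(T)=\si(g)T\pi(g)^{-1},\qquad L(T)=\sup_{X\ne0}\frac{\|\al_{e^X}(T)-T\|}{|X|}.\]
We use this notation for every pair of representations, including $\si=\pi$. The seminorm $L$ satisfies the Leibniz inequality, and $L(T^*)=L(T)$. Fourier inversion gives $L(f(A))\le C_fL(A)$ for self-adjoint $A$ and $f\in C_c^\infty(\R)$, with the same constant for all translates of $f$. By \cite[Proposition 2.3]{Gao}, $\rho(\pi,\si)$ is the infimum of $L(U)$ over the unitaries $U:\cH_\pi\ten\ell_2\to\cH_\si\ten\ell_2$.

When $\ell$ and $r$ are fixed, we abbreviate $\Omega=\Omega_\ell$ and $|X|_\ell=|X|_{\ell,r}$, and set
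\[\Lambda=(r^4-\Omega^2)^{\frac12},\qquad U(X)=e^{-i\ell(X)}\pi(e^X),\qquad D(X)=d\pi(X)-i\ell(X).\]
We identify $\g^*$ with $\g$, so that the dual norm of $|\cdot|_\ell$ is $|\eta|_*=|\Lambda^{-1/2}\eta|$. A unit vector $v$ is $K$-localized if and only if it lies in the domain of every generator and $\|D(X)v\|\le K|X|_\ell$ for all $X$. In that case $g\mapsto\pi(g)v$ is $C^1$.

\begin{lemma}\label{metric}
For all $X,Y\in\g$,
\begin{enumerate}
\item[i)] $r|X|\le|X|_\ell$ and $|\ell([X,Y])|\le|X|_\ell|Y|_\ell$;
\item[ii)] $|[X,Y]|_\ell\le C(|X|_\ell|Y|+|X||Y|_\ell)\le 2Cr^{-1}|X|_\ell|Y|_\ell$;
\item[iii)] $|X|_{\ell,r}\le|X|_{\ell,r'}\le\frac{r'}r|X|_{\ell,r}$ if $r\le r'$;
\item[iv)] $|X|_{\ell,r}\le2|X|_{\ell',r}$ if $|\ell-\ell'|\le r^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part i) holds because $\Lambda\ge r^2$, $\Lambda$ commutes with $\Omega$, and $\|\Omega\Lambda^{-1}\|\le1$. Parts iii) and iv) follow from operator monotonicity of the square root. For iv), note that $\|\Omega_\ell-\Omega_{\ell'}\|\le r^2$ gives $r^4-\Omega_\ell^2\le3(r^4-\Omega_{\ell'}^2)$.

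For ii), the Jacobi identity
\[\ell([[X,Y],Z])=\ell([X,[Y,Z]])-\ell([Y,[X,Z]])\]
gives $|\Omega[X,Y]|\le|\Omega X||Y|+|X||\Omega Y|$. If $X,Y$ are unit eigenvectors of $\Lambda$ with eigenvalues $a,b$, then
\[|[X,Y]|_\ell^2\le|\Lambda[X,Y]|\le r^2+a+b\le2(\sqrt a+\sqrt b)^2.\]
The general case follows by expanding in an eigenbasis.
\end{proof}

Let $X*Z$ be the Baker--Campbell--Hausdorff series, and put $\omega(X,Z)=\ell(X*Z-X-Z)$. By Lemma \ref{metric}, a bracket of $m\ge2$ vectors from the unit ball of $|\cdot|_\ell$ has norm at most $(C/r)^{m-1}$, and the value of $\ell$ on it is at most $(C/r)^{m-2}$ in modulus. So for $|X|_\ell,|Z|_\ell\le M$ and $r\ge C_M$ we have the approximate Weyl relations
\begin{equation}\label{weyl}
\begin{gathered}
U(X)U(Z)=e^{i\omega(X,Z)}U(X*Z),\\
X*Z=X+Z+O(r^{-1}),\qquad \omega(X,Z)=\tfrac12\ell([X,Z])+O(r^{-1}).
\end{gathered}
\end{equation}
The error terms are power series. In coordinates orthonormal for $|\cdot|_\ell$, their derivatives of order $k$ are bounded by $C_{M,k}/r$. We use these coordinates to normalize the Lebesgue measure $dZ$.

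The next lemma says that a displacement of $\ell$ which is bounded for $|\cdot|_*$ is a motion along the orbit, up to a Euclidean error $O(r)$ and a smaller remainder.

\begin{lemma}\label{split}
Let $|\eta|_*,|\zeta|_*\le M\le r$. There are $X\in\g$ and $\eta^0\in\g^*$ with $|X|_\ell\le|\eta|_*$, $|\eta^0|\le r|\eta|_*$ and
\[\big|(\ell+\zeta+\eta)\circ e^{\ad X}-(\ell+\zeta+\eta^0)\big|_*\le CMr^{-1}|\eta|_*.\]
\end{lemma}
\begin{proof}
Take $X=\Omega\Lambda^{-2}\eta$ and $\eta^0=r^4\Lambda^{-2}\eta$. They satisfy the stated bounds, and $\eta+\Omega X=\eta^0$. By Lemma \ref{metric}, for $|Y|_\ell\le1$,
\[|e^{\ad X}Y-Y|_\ell\le Cr^{-1}|X|_\ell,\qquad|\ell(e^{\ad X}Y-Y-[X,Y])|\le Cr^{-1}|X|_\ell^2.\]
Since $\ell([X,Y])=\lan\Omega X,Y\ran$, the estimate follows.
\end{proof}

For $0<\delta\le1$ let $\psi_\delta$ be a fixed smooth probability density on the unit ball, rescaled to $\{|Z|_\ell\le\delta\}$. Put
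\[\Phi_\delta=\int\psi_\delta(Z)U(Z)\,dZ.\]

\begin{lemma}\label{smooth}
If $r\ge C$, then $\|D(Y)^m\Phi_\delta\|\le C_\delta|Y|_\ell^m$ for $m\le n+1$. If $v$ is $K$-localized and $\delta\le\frac1{2K}$, then $\|\Phi_\delta v\|\ge\frac12$.
\end{lemma}
\begin{proof}
Let $|Y|_\ell=1$. Apply \eqref{weyl} to $U(tY)\Phi_\delta$ and take $tY*Z$ as the new variable. This gives $U(tY)\Phi_\delta=\int\psi(t,Z)U(Z)\,dZ$, where the first $n+1$ derivatives of $\psi$ in $t$ have $L_1$-norm at most $C_\delta$. The second claim follows from $\|\Phi_\delta v-v\|\le K\delta$.
\end{proof}

We now show that the constant of localization can be reset to a fixed value by moving $\ell$ slightly. The operator $F$ below records that the vector stays in a prescribed part of the Hilbert space.

\begin{lemma}\label{step}
There is a constant $K_0\ge1$, depending only on $n$, with the following property. Let $K\ge1$ and $r\ge C_K$, let $v$ be $K$-localized at $(\ell,r)$, and let $F\in B(\cH_\pi)$. Then there is a vector $w$, $K_0$-localized at some $(\ell',r)$, such that
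\[|\ell'-\ell|\le C_Kr,\qquad\|Fw\|\le2\|Fv\|+C_Kr^{-1}L(F).\]
\end{lemma}
\begin{proof}
Let $|Y|_\ell,|Z|_\ell\le1$. Differentiating \eqref{weyl} shows that $D(Y)U(Z)v$ and $U(Z)D(Y)v$ both have the form $(\partial_{Y+b}+i\gamma)U(Z)v$, with $|b|_\ell\le C/r$ and $|\gamma|\le1$. Here $\partial$ is the directional derivative in $Z$. The second expression gives $\|\partial_YU(Z)v\|\le2(K+1)$. The first then gives
\[\|(D(Y)-\partial_Y)U(Z)v\|\le1+C(K+1)r^{-1}\le2.\]

Fix a real smooth function $\chi$ supported in $\{|Z|_\ell\le1\}$ with $\int\chi^2=1$. Set
\[v_\eta=(2\pi)^{-\frac n2}\int\chi(Z)e^{-i\eta(Z)}U(Z)v\,dZ,\qquad\eta\in\g^*.\]
By Plancherel's theorem, $\|v_\eta\|^2d\eta$ is a probability measure. Integrating by parts, we obtain
\begin{align*}
\int\|(D(Y)-i\eta(Y))v_\eta\|^2d\eta&\le(2+\|\partial_Y\chi\|_2)^2\le C,\\
\int|\eta|_*^2\,\|v_\eta\|^2d\eta&\le C_K,\\
\int\|Fv_\eta\|^2d\eta&\le(\|Fv\|+r^{-1}L(F))^2.
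\end{align*}
The last line uses $|Z|\le r^{-1}$ on the support of $\chi$. Sum the first line over an orthonormal basis for $|\cdot|_\ell$, and apply Markov's inequality with factor $4$ to each of the three estimates. We find $\eta$ with $|\eta|_*\le C_K$ such that $u=v_\eta/\|v_\eta\|$ satisfies
\[\|d\pi(Y)u-i(\ell+\eta)(Y)u\|\le C|Y|_\ell,\qquad\|Fu\|\le2(\|Fv\|+r^{-1}L(F))\]
for all $Y$. The constant $C$ does not depend on $K$.

Take $X,\eta^0$ from Lemma \ref{split} with $\zeta=0$. Put $w=\pi(e^{-X})u$ and $\ell'=\ell+\eta^0$. Since $d\pi(Y)w=\pi(e^{-X})\,d\pi(e^{\ad X}Y)u$,
\[\|d\pi(Y)w-i\ell'(Y)w\|\le(2C+C_Kr^{-1})|Y|_\ell\le(2C+1)|Y|_\ell\]
for large $r$. Also $|\eta^0|\le C_Kr\le r^2$, so Lemma \ref{metric} iv) applies, and we take $K_0=4C+2$. Finally $\|Fw\|\le\|Fu\|+|X|L(F)$, and $|X|\le C_K/r$.
\end{proof}

\begin{prop}\label{descent}
\begin{enumerate}
\item[i)] If $\pi$ has a $K$-localized vector at $(\ell,r)$, where $K\ge1$ and $r\ge r_0$, then $\dist(\ell,S(\pi))\le C_Kr$.
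\item[ii)] If $F\in B(\cH_\pi)$ has a nonzero kernel, then there is a vector $w$, $K_0$-localized at some $(\ell,r_0)$, with $\|Fw\|\le Cr_0^{-1}L(F)$. In particular $S(\pi)\neq\emptyset$.
\end{enumerate}
\end{prop}
\begin{proof}
We take $r_0$ so large that Lemma \ref{step} applies with $K=4K_0$ at all resolutions $r\ge r_0$. A vector $v$ that is $K_0$-localized at $(\ell,4r)$ is $4K_0$-localized at $(\ell,r)$. So there is a vector $w$, $K_0$-localized at $(\ell',r)$, with
\begin{equation}\label{iter}
|\ell'-\ell|\le Cr,\qquad r\|Fw\|\le\tfrac12\cdot4r\|Fv\|+CL(F).
\end{equation}

For i), increase $r$ to the first number $4^jr_0$ at which Lemma \ref{step} applies with the given $K$. Apply that lemma once, and then \eqref{iter} $j$ times, with $F=0$. The displacements form a geometric series with sum at most $C_Kr$.

For ii), take a unit vector $u\in\ker F$, and let $\ell=0$, so that $|X|_\ell=r|X|$. Then $\Phi_1u\to u$ as $r\to\infty$, and $\|F\Phi_1u\|\le L(F)/r$. For large $r=4^jr_0$, Lemmas \ref{smooth} and \ref{step} give a $K_0$-localized vector $v$ at resolution $r$ with $r\|Fv\|\le CL(F)$. By \eqref{iter}, a bound of this form persists down to $r_0$, with a constant independent of $j$.
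\end{proof}

\section{Hilbert--Schmidt intertwiners}
In this section we couple two representations which have localized vectors at the same point. We first need the decay of matrix coefficients.

\begin{lemma}\label{decay}
Let $r\ge C$, and let $v\in\cH_\si$ be a unit vector with $\|D(Y)^{n+1}v\|\le A|Y|_\ell^{n+1}$ for all $Y$. Then
\[|\lan\si(e^Z)v,v\ran|\le C_A(1+|Z|_\ell)^{-n-1},\qquad|Z|\le r^{-1}.\]
\end{lemma}
\begin{proof}
We may assume $|Z|_\ell\ge2\sqrt n$. Choose an eigenvalue $a$ of $\Lambda$ such that the component $Z_a$ of $Z$ in its eigenspace satisfies $|Z_a|_\ell\ge|Z|_\ell/\sqrt n$. Since $2\le|Z_a|_\ell\le\sqrt a/r$, we have $a\ge4r^2$, and so $|\Omega Z_a|\ge\frac a2|Z_a|$. Put $Y=\Omega Z_a/(\sqrt a\,|\Omega Z_a|)$. Then
\[|Y|_\ell=1,\qquad r|Z|_\ell|Y|\le\sqrt n,\qquad\ell([Z,Y])\ge\frac{|Z|_\ell}{2\sqrt n}.\]

Consider the norm $N(X)=|X|_\ell+r|Z|_\ell|X|$. We have $N(Y)\le C$, and Lemma \ref{metric} ii) gives $N([Z,X])\le Cr^{-1}N(X)$ for all $X$. Hence
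\[Y':=e^{-\ad Z}Y=Y-[Z,Y+Y''],\qquad|Y'|_\ell\le C,\quad|Y''|_\ell\le Cr^{-1}.\]
For large $r$, Lemma \ref{metric} i) now gives $|\ell(Y')-\ell(Y)|\ge c|Z|_\ell$.

Consider the spectral measures of $-i\,d\si(Y)$ for the vectors $v$ and $\si(e^Z)v$. Since $d\si(Y)\si(e^Z)=\si(e^Z)d\si(Y')$, their moments of order $2n+2$ about $\ell(Y)$ and $\ell(Y')$, respectively, are at most $C_A$. Cut the real line halfway between these two points. On each half-line, the spectral component of one of the two vectors has norm at most $C_A|Z|_\ell^{-n-1}$. This bounds their inner product.
\end{proof}

\begin{prop}\label{couple}
Let $K\ge1$ and $r\ge C_K$. Suppose that $v\in\cH_\si$ and $w\in\cH_\pi$ are both $K$-localized at $(\ell,r)$. Then there is an operator $\Xi:\cH_\pi\to\cH_\si$ of Hilbert--Schmidt norm one such that
\begin{enumerate}
\item[i)] $\|\al_{e^Y}(\Xi)-\Xi\|_2\le C_Kr|Y|$ for all $Y\in\g$;
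\item[ii)] $\|\Xi F\|_2\le C_K(\|Fw\|+r^{-1}L(F))$ for all self-adjoint $F\in B(\cH_\pi)$.
\end{enumerate}
\end{prop}

The point is that i) involves the fixed norm $|Y|$. The rank-one operator $v\ten\bar w=\lan\,\cdot\,,w\ran v$ satisfies such an estimate only with $|Y|_\ell$, which is unbounded in $\ell$.

\begin{proof}
Replace $v$ by the normalization of $\Phi_{1/2K}v$. By Lemma \ref{smooth}, the new $v$ is $C_K$-localized and satisfies the hypothesis of Lemma \ref{decay} with $A=C_K$. We will choose $R\ge6$ depending on $K$, and then take $r$ large. The constants $C_K$ below do not depend on $R$.

Let $\chi=\chi_s$ and $k=k_s$ be the functions \eqref{chi} of the Appendix, with $s=Rr$. For $|X|_\ell\le R$ put
\[v_X=\si(e^X)v,\qquad\Xi_X=\int\chi(g)\,\si(g)v_X\ten\overline{\pi(g)w}\,dg.\]
We will take for $\Xi$ one of the $\Xi_X$, normalized.

We begin with upper bounds. We have $\lan\si(e^Z)v_X,v_X\ran=\lan\si(e^{Z'})v,v\ran$, where $Z'=e^{-\ad X}Z$. For large $r$, $|Z'|\le2|Z|$ and $|Z'|_\ell\ge\frac12|Z|_\ell$. So Lemma \ref{decay} gives
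\begin{equation}\label{dec}
|\lan\si(e^Z)v_X,v_X\ran|\le C_K(1+|Z|_\ell)^{-n-1},\qquad|Z|\le3/s.
\end{equation}
The right side is integrable. By the Schur test, every continuous $\cH_\pi$-valued function $u$ supported in the support of $\chi$ satisfies
\[\Big\|\int\si(g)v_X\ten\overline{u(g)}\,dg\Big\|_2^2\le C_K\int\|u(g)\|^2dg.\]
Apply this to $u(g)=(Y\chi)(g)\pi(g)w$ and to $u(g)=\chi(g)F\pi(g)w$. We get
\begin{equation}\label{upper}
\begin{gathered}
\|\al_{e^Y}(\Xi_X)-\Xi_X\|_2\le C_KRr|Y|,\\
\|\Xi_XF\|_2\le C_K(\|Fw\|+r^{-1}L(F)).
\end{gathered}
\end{equation}

It remains to bound some $\|\Xi_X\|_2$ from below. Write $U_\si,U_\pi$ for the operators $U$ of the two representations. With $g=e^Z$,
\[\|\Xi_X\|_2^2=\int k(g)\,\lan U_\si(Z)v_X,v_X\ran\,\overline{\lan U_\pi(Z)w,w\ran}\,dg.\]
For $|Z|_\ell\le M$, the relations \eqref{weyl} give
\[U_\si(-Z)U_\si(-X)U_\si(Z)U_\si(X)=e^{i\ell([Z,X])+i\varepsilon}\,U_\si(Z''),\]
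where $|\varepsilon|+|Z''|_\ell\le C_{R,M}/r$. Moreover $\|U_\si(Z'')v-v\|\le C_K|Z''|_\ell$. On the region $|Z|_\ell>M$ we use \eqref{dec}, for $X$ and for $0$. With $\phi(Z)=\lan U_\si(Z)v,v\ran\overline{\lan U_\pi(Z)w,w\ran}$, we obtain
\begin{equation}\label{approx}
\Big|\,\|\Xi_X\|_2^2-\int k(g)e^{i\ell([Z,X])}\phi(Z)\,dg\Big|\le\frac{C_K}M+\frac{C_{K,R,M}}r.
\end{equation}

There may be cancellation in this integral, and we remove it by averaging over $X$. Fix a smooth probability density $\nu$ on $\{|x|\le1\}$ whose Fourier transform $\hat\nu$ is nonnegative. Let $X=R\Lambda^{-1/2}x$, where $x$ has law $\nu$. The average of the integral in \eqref{approx} is $\int m\phi\,dg$, where
\[m(Z)=k(e^Z)\,\hat\nu(R\Lambda^{-\frac12}\Omega Z)\ge0.\]
From $\Lambda^2=r^4-\Omega^2$ we have
\[|\Lambda^{-\frac12}\Omega Z|\le|Z|_\ell\le|\Lambda^{-\frac12}\Omega Z|+r|Z|.\]
Since $Rr|Z|\le3$ on the support of $k$, and $\hat\nu$ is a Schwartz function,
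\[m(Z)\le C(1+R|Z|_\ell)^{-n-2}.\]
Also $m(Z)\ge c$ for $|Z|_\ell\le c/R$, and $|\phi(Z)-1|\le C_K|Z|_\ell$. Therefore
\[\operatorname{Re}\int m\phi\,dg\ge cR^{-n}-C_KR^{-n-1}.\]
Choose $R$, then $M$, and then $r$ large, in terms of $K$. By \eqref{approx}, some $X$ has $\|\Xi_X\|_2^2\ge\frac c2R^{-n}$. Together with \eqref{upper}, this proves the proposition.
\end{proof}

\section{Bounded perturbations of representations}
We now pass from the Hilbert--Schmidt norm to the operator norm. For $s\ge s_0$ let $\mu_s$ be the probability density \eqref{mu} of the Appendix, and put
\[\cE_s(T)=\int\mu_s(g)\al_g(T)\,dg.\]
Then $L(\cE_s(T))\le Cs\|T\|$.

\begin{lemma}\label{regular}
If $V$ is an isometry with $\|\cE_s(V)-V\|\le\frac12$, then there is an isometry $V'$ between the same spaces with $L(V')\le Cs$.
\end{lemma}
\begin{proof}
The operator $T=\cE_s(V)$ has $L(T)\le Cs$ and $\frac14\le T^*T\le1$. Take $V'=T(T^*T)^{-1/2}$.
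\end{proof}

\begin{theorem}\label{onesided}
Suppose that $\dist(\ell,S(\si))\le\Delta$ for every $\ell\in S(\pi)$. Then there is an isometry $V:\cH_\pi\to\cH_\si\ten\ell_2$ with $L(V)\le C(1+\Delta)$.
\end{theorem}
\begin{proof}
Put $r=r_0+\Delta$, $\mu=\mu_{s_0}$ and $\cE=\cE_{s_0}$. For a trace class operator $a$ on $\cH_\pi$ write $\tilde a=\int\mu(h)\al_{h^{-1}}(a)\,dh$, so that $\Tr(\tilde aW)=\Tr(a\,\cE(W))$. A small number $\delta>0$, depending only on $n$, will be chosen in Step 2, and it determines $r_0$ in Step 1. The constants $C$ in these two steps depend on neither. We identify all separable infinite dimensional multiplicity spaces with $\ell_2$.

\emph{Step 1.} Let $F$ be self-adjoint with nonzero kernel. Take $w$ and $\ell\in S(\pi)$ from Proposition \ref{descent} ii). There is $\ell'\in S(\si)$ with $|\ell-\ell'|\le r$. By Lemma \ref{metric}, a vector that is $K_0$-localized at $(\ell',r_0)$ is $(2K_0+1)$-localized at $(\ell,r)$, and so is $w$. For large $r_0$, Proposition \ref{couple} gives $\Xi$ with
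\begin{equation}\label{energy}
\|\Xi\|_2=1,\qquad\|\al_{e^Y}(\Xi)-\Xi\|_2\le C_1r|Y|\quad(Y\in\g),
\end{equation}
and $\|\Xi F\|_2\le CL(F)/r_0$. Here $C_1$ depends only on $n$.

Let $\cM$ be the set of operators $\Xi^*\Xi$, where $\Xi:\cH_\pi\to\cH_\si\ten\ell_2$ satisfies \eqref{energy}. Taking direct sums shows that $\cM$ is convex. We claim that for every density operator $a$ on $\cH_\pi$ there is $m\in\cM$ with
\begin{equation}\label{marginal}
\|\tilde a-\tilde m\|_1\le4\delta.
\end{equation}
Otherwise the Hahn--Banach theorem gives a self-adjoint contraction $W$ such that
\[\Tr(m\,\cE(W))\le\Tr(a\,\cE(W))-4\delta\le t-4\delta,\qquad m\in\cM,\]
where $t$ is the largest point in the spectrum of $\cE(W)$. Fix a real $f\in C_c^\infty(\R)$ with $f=1$ on $[-2,-2\delta]$ and $f=0$ on $[-\delta,\infty)$. Then $F=f(\cE(W)-t)$ has a nonzero kernel, $L(F)\le C_\delta$, and $\cE(W)\ge t-2\delta-2F^2$. For the corresponding $\Xi$,
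\[\Tr(\Xi^*\Xi\,\cE(W))\ge t-2\delta-C_\delta r_0^{-2}.\]
We fix $r_0$ so large that $C_\delta r_0^{-2}\le\delta$. This is a contradiction, and the claim follows.

\emph{Step 2.} For an isometry $T:\cH_\pi\to\cH_\si\ten\ell_2$ put
\[A(T)=\int\mu_s(g)\,|\al_g(T)-T|^2dg,\]
where $s$ is a large multiple of $r$. We show that for every density operator $a$ some $T$ satisfies $\Tr(aA(T))\le\frac1{32}$.

Take $m=\Xi^*\Xi$ as in \eqref{marginal}. Define $\tilde\Xi:\cH_\pi\to L_2(\mu;\cH_\si\ten\ell_2)$ by $(\tilde\Xi\xi)(h)=\al_{h^{-1}}(\Xi)\xi$. Then $\tilde\Xi^*\tilde\Xi=\tilde m$. Since $\|\Ad_h^{\pm1}\|\le2$ on the support of $\mu$, $\tilde\Xi$ satisfies \eqref{energy} with $2C_1$. After enlarging the multiplicity, write $\tilde\Xi=T_0\tilde m^{1/2}$ with $T_0$ an isometry. The Araki--Yamagami inequality \cite{AY} states that $\||x|-|y|\|_2\le\sqrt2\|x-y\|_2$. It gives
\begin{align*}
\|(\al_g(T_0)-T_0)\tilde m^{\frac12}\|_2&\le\|\tilde m^{\frac12}-\al_g(\tilde m^{\frac12})\|_2+\|\al_g(\tilde\Xi)-\tilde\Xi\|_2\\
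&\le3\|\al_g(\tilde\Xi)-\tilde\Xi\|_2.
\end{align*}
By \eqref{marginal},
\begin{equation}\label{state}
\Tr\big(\tilde a\,|\al_{e^Y}(T_0)-T_0|^2\big)\le Cr^2|Y|^2+16\delta.
\end{equation}

Define the isometry $T:\cH_\pi\to L_2(\mu;\cH_\si\ten\ell_2)$ by $(T\xi)(h)=\al_h(T_0)\xi$. Then
\[A(T)=\iint\mu(h)\mu_s(g)\,\al_h\big(|\al_{h^{-1}gh}(T_0)-T_0|^2\big)\,dg\,dh.\]
For each $h$, the law of $\log(h^{-1}gh)$ is at most $C$ times the uniform law on $\{|Y|\le2/s\}$. So \eqref{state} gives
\[\Tr(aA(T))\le C(r^2s^{-2}+\delta).\]
We choose $\delta$ and the ratio $s/r$, in terms of $n$, so that this is at most $\frac1{32}$.

\emph{Step 3.} The set of all $A(T)$ is convex, again by taking direct sums. Let $E\subset\cH_\pi$ be finite dimensional. Then some $T$ satisfies $\lan A(T)\xi,\xi\ran\le\frac1{16}\|\xi\|^2$ on $E$. Indeed, otherwise we could separate the compressions of the $A(T)$ to $E$ from the open convex set $\{B=B^*:B<\frac1{16}\}$. The separating functional is positive, and it gives a density $a$ with $\Tr(aA(T))\ge\frac1{16}$ for all $T$, contrary to Step 2.

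By Lemma \ref{partition} there are positive finite rank operators $e_j$ with $\sum e_j^2=1$ and $\sum\|\al_g(e_j)-e_j\|\le\frac14$ on the support of $\mu_s$. Choose $T_j$ as above for the range of $e_j$, and define the isometry $V\xi=(T_je_j\xi)_j$. We have
\[\al_g(T_je_j)-T_je_j=(\al_g(T_j)-T_j)e_j+\al_g(T_j)(\al_g(e_j)-e_j).\]
Hence, for a unit vector $\xi$,
\[\|(\cE_s(V)-V)\xi\|\le\lan A(V)\xi,\xi\ran^{\frac12}\le\Big(\sum_j\lan A(T_j)e_j\xi,e_j\xi\ran\Big)^{\frac12}+\frac14\le\frac12.\]
Lemma \ref{regular} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose first that $\Delta=d_H(S(\pi),S(\si))$ is finite. Put $\cH=\cH_\pi\ten\ell_2$ and $\cH'=\cH_\si\ten\ell_2$. Amplifying Theorem \ref{onesided} gives an isometry $V:\cH\to\cH'$ with $L(V)\le C(1+\Delta)$. Let $p=VV^*$. The formula
\[W(x,y_1,y_2,\dots)=\big(Vx+(1-p)y_1,\ py_1+(1-p)y_2,\ py_2+(1-p)y_3,\ \dots\big)\]
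defines a unitary from $\cH\oplus(\cH'\ten\ell_2)$ onto $\cH'\ten\ell_2$, with $L(W)\le L(V)+2L(p)\le5L(V)$. Since $\cH'\ten\ell_2\cong\cH'$ as representations, we regard $W$ as a unitary $\cH\oplus\cH'\to\cH'$. Exchanging $\pi$ and $\si$ gives a unitary $W':\cH\oplus\cH'\to\cH$ with the same bound. Thus
\[\rho(\pi,\si)\le L(WW'^*)\le C(1+\Delta).\]

Conversely, let $V:\cH_\pi\to\cH_\si\ten\ell_2$ be any isometry with $L(V)<\infty$, and put $r=r_0+L(V)$. If $v$ is $K_0$-localized at $(\ell,r_0)$, then $Vv$ is $(K_0+1)$-localized at $(\ell,r)$ for $\si^\infty$. Summing $\|D(Y)Vv\|^2$ over an orthonormal basis for $|\cdot|_\ell$, we see that some normalized component of $Vv$ is $\sqrt n(K_0+1)$-localized for $\si$. By Proposition \ref{descent} i),
\begin{equation}\label{converse}
\dist(\ell,S(\si))\le C(1+L(V)),\qquad\ell\in S(\pi).
\end{equation}
Apply this to the restrictions of a unitary $U:\cH\to\cH'$ and of its inverse.
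\end{proof}

\section{Perturbations and coadjoint orbits}
We now compare $S(\pi)$ with the sets predicted by the orbit method. The first step is a reduction to irreducible representations.

\begin{lemma}\label{weak}
The set $S(\pi)$ is within Hausdorff distance $C$ of the union of the sets $S(\pi')$, where $\pi'$ is irreducible and weakly contained in $\pi$.
\end{lemma}
\begin{proof}
Fix $\ell$ and take $r=r_0$. Then $\Phi_{1/2K_0}=\pi(f)$ for some $f\in L_1(G)$ independent of $\pi$, and $\|\pi(f)\|=\sup_{\pi'}\|\pi'(f)\|$. For any representation $\tau$, Lemma \ref{smooth} shows that $\ell\in S(\tau)$ implies $\|\tau(f)\|\ge\frac12$. It also shows that $\|\tau(f)\|>\frac13$ gives a $C$-localized vector, so that $\dist(\ell,S(\tau))\le C$ by Proposition \ref{descent}. Use these two implications for $\pi$ and $\pi'$, in both orders.
\end{proof}

Let $0<a\le1$. Call a closed subgroup $H\subset G$ \emph{$a$-embedded} if $\exp$ is injective on $\{|Z|\le a\}$ and, for every $g\in G$, the conditions $|Z|\le a$ and $e^Z\in gHg^{-1}$ imply $Z\in\Ad_g\h$. A closed connected subgroup of an exponential group is $1$-embedded. If $G/H$ is compact, then $H$ is $a$-embedded for some $a$; this includes the parabolic subgroups of linear semisimple groups.

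\begin{prop}\label{induced}
Let $H$ be $a$-embedded, and let $\tau$ be a unitary character of $H$ with differential $i\ell_0|_\h$. Put $\pi=\Ind_H^G\tau$ and $\cO=\Ad^*(G)(\ell_0+\h^\perp)$. Then $d_H(S(\pi),\cO)\le C/a$.
\end{prop}
\begin{proof}
The representation $\pi$ acts by left translation on functions satisfying $v(gh)=\tau(h)^{-1}\kappa(h)v(g)$, where $\kappa$ is the square root of the ratio of the modular functions of $H$ and $G$. See \cite[Chapter 6]{Fo}.

Let $\ell\in S(\pi)$, and let $r\ge r_0$ be a large constant. There is a vector $v$ that is $K_0$-localized at $(\ell,r)$. For almost every $g$ and all $Y\in\Ad_g\h$, the covariance condition gives
\[(D(Y)v)(g)=\big(i(\Ad_g^*\ell_0-\ell)(Y)+b\big)v(g)\]
with $b$ real. For $|\cdot|_\ell$, the norm of the restriction of $\Ad_g^*\ell_0-\ell$ to $\Ad_g\h$ is the $|\cdot|_*$-distance from $\ell$ to $\Ad_g^*(\ell_0+\h^\perp)$. So for an orthonormal basis $Y_j$ of $|\cdot|_\ell$,
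\[\sum_j|(D(Y_j)v)(g)|^2\ge\inf_{\ell'\in\cO}|\ell'-\ell|_*^2\;|v(g)|^2.\]
Integrating over $G/H$, we find $\ell+\eta_0\in\cO$ with $|\eta_0|_*\le K:=2\sqrt nK_0$.

Now apply Lemma \ref{split} repeatedly, with $M=2K$ and $\zeta_0=0$. We take $r$ so large that $CM/r\le\frac12$ there. At each step we add $\eta^0$ to $\zeta_j$ and call the remainder $\eta_{j+1}$. Since $\cO$ is invariant, this gives points
\[\ell+\zeta_j+\eta_j\in\cO,\qquad|\eta_j|_*\le2^{-j}K,\qquad|\zeta_j|\le2Kr(1-2^{-j}).\]
The lemma keeps applying because $|\zeta_j|_*\le|\zeta_j|/r\le M$. Hence $\dist(\ell,\cO)\le2Kr$.

Conversely, let $\ell\in\cO$. After conjugating $(H,\tau)$ we may assume that $\ell\in\ell_0+\h^\perp$. For $f\in C_c(G)$ put $Jf(g)=\int_Hf(gh)\tau(h)\kappa(h)^{-1}dh$. The map $J$ intertwines left translation with $\pi$, and
\begin{equation}\label{blattner}
\|Jf\|^2=\int_G\int_Hf(gh)\overline{f(g)}\,\tau(h)\kappa(h)^{-1}\,dh\,dg.
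\end{equation}
Let $r=C/a\ge r_0$. Take $f(e^Z)=\psi(Z)e^{-i\ell(Z)}$, where $\psi\ge0$ is a fixed smooth function supported in $\{|Z|_\ell\le\frac12\}$ and equal to $1$ on $\{|Z|_\ell\le\frac14\}$. Normalize the Haar measures of $G$ and $H$ by the norm $|\cdot|_\ell$.

Where the integrand in \eqref{blattner} is nonzero, we have $g=e^Z$ and $h=e^Y$ with $|Y|_\ell\le2$. So $Y\in\h$, and $\frac12\le\kappa(h)\le2$. The integrand has phase $e^{-i\omega(Z,Y)}$, and $|\omega(Z,Y)|\le1$ by \eqref{weyl}. Therefore $\|Jf\|\ge c$. Again by \eqref{weyl}, $D(X)Jf=Jf_X$, where $f_X$ is supported in the support of $f$ and $|f_X|\le C|X|_\ell$. So \eqref{blattner} gives $\|D(X)Jf\|\le C|X|_\ell$. Thus $\pi$ has a $C$-localized vector at $(\ell,r)$, and $\dist(\ell,S(\pi))\le C/a$ by Proposition \ref{descent}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exp}]
The irreducible representation attached to the orbit of $\ell_0$ is induced from the character $e^Y\mapsto e^{i\ell_0(Y)}$ of a closed connected subgroup $H$ satisfying Pukanszky's condition $\Ad^*(H)\ell_0=\ell_0+\h^\perp$ \cite[Chapitre VI]{Ber}. So the set $\cO$ of Proposition \ref{induced} is the orbit of $\ell_0$. The theorem now follows from Lemma \ref{weak}.
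\end{proof}

\begin{proof}[Proof of Theorem \ref{nil}]
Pulling back to the free nilpotent group of step $s$ on $d$ generators changes neither $\rho_0$ nor $d_0$. So assume that $G$ is this group, with a fixed inner product on $\g$. For $t>0$ there is an automorphism with $X_j\mapsto tX_j$. Composing $\pi$ and $\si$ with it multiplies both $\rho_0(\pi,\si)$ and $d_0(\cO(\pi),\cO(\si))$ by $t$. It therefore suffices to show that if one of these numbers is less than $1$, then the other is bounded in terms of $d$ and $s$.

If $d_0(\cO(\pi),\cO(\si))<1$, then $d_H(\cO(\pi),\cO(\si))$ is bounded. By Theorems \ref{main} and \ref{exp}, so are $\rho(\pi,\si)$ and $\rho_0(\pi,\si)$.

If $\rho_0(\pi,\si)<1$, there is a unitary $U$ with $\|\al_{e^{tX_j}}(U)-U\|\le|t|$ for all $t$ and $j$. By Chow's theorem, the finite products $\prod_ke^{t_kX_{j_k}}$ with $\sum|t_k|\le\frac12$ contain a neighborhood of the identity. On this fixed neighborhood $\|\al_g(U)-U\|\le\frac12$. Lemma \ref{regular} and \eqref{converse}, applied to $U$ and $U^*$, bound $d_H(S(\pi),S(\si))$. By Theorem \ref{exp}, $d_H(\cO(\pi),\cO(\si))$ is bounded, and hence so is $d_0(\cO(\pi),\cO(\si))$.
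\end{proof}

\begin{rem}\label{examples}
For a representation induced from a character of a closed connected subgroup, the same proof allows us to use the set $\cO$ of Proposition \ref{induced} in Theorem \ref{nil}.

The regular representation $\lambda_\theta$ of the relations $[P_j,P_k]=-i\theta_{jk}I$ is induced from the center of the free two-step group. Its set is $\{\ell:\ell([X_j,X_k])=\theta_{jk}\}$. So $\rho_0(\lambda_\theta,\lambda_{\theta'})$ is comparable to $\max_{j,k}|\theta_{jk}-\theta'_{jk}|^{1/2}$.

For a real polynomial $p$ of degree $m$, the pair $(P,p(Q))$ on $L_2(\R)$ generates a representation of a nilpotent group of step $m+1$. Its orbit is
\[\{(\xi,p(x),p'(x),\dots,p^{(m)}(x)):\ \xi,x\in\R\}.\]
So two such pairs are at finite distance exactly when the curves traced by the jets of the two polynomials are. For $x^3+x$ and $y^3$, the bijection $y=(x^3+x)^{1/3}=x+\frac1{3x}+O(x^{-3})$ matches the jets up to a bounded error. For $x^2$ and $2y^2$, matching the first derivatives forces $y=x/2+O(1)$, and then $x^2-2y^2$ is unbounded. This proves the two assertions in the Introduction.
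\end{rem}

\begin{rem}
Theorem \ref{main} applies to semisimple groups, and Proposition \ref{induced} computes $S(\pi)$ for their representations induced from characters of parabolic subgroups. We have not computed it for general irreducible representations of these groups. It is natural to ask whether $S(\pi)$ is then at finite distance from the wave front set of $\pi$. If so, Theorem \ref{main} would give only finitely many classes of irreducible representations up to bounded perturbation in infinite multiplicity.
\end{rem}

\section{Appendix: Local groups and partitions of unity}
For $|X|,|Y|\le\frac13$ the series $X*Y$ converges and $e^Xe^Y=e^{X*Y}$. The integrals over small elements $g=e^Z$ in Sections 3 and 4 are taken over this local group, so $\exp$ need not be injective. Its left Haar measure is
\[dg=j(Z)\,dZ,\qquad j(Z)=\det\frac{1-e^{-\ad Z}}{\ad Z}.\]
The derivatives of $*$ and $j$ near $0$ are bounded in terms of $n$. Write $(Yf)(g)=\frac d{dt}f(e^{-tY}g)|_{t=0}$.

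There is $s_0\ge10$, depending only on $n$, such that for $s\ge s_0$ a rescaled bump function gives smooth functions $\mu_s,\chi_s\ge0$, supported in $\{|Z|\le1/s\}$, with the following properties. First,
\begin{equation}\label{mu}
\int\mu_s\,dg=1,\qquad\|Y\mu_s\|_1\le Cs|Y|,
\end{equation}
and $\mu_s\,dg$ is at most $C$ times the uniform law on that ball. Second, with $k_s(g)=\int\chi_s(h)\chi_s(hg)\,dh$,
\begin{equation}\label{chi}
\|\chi_s\|_2=1,\qquad\|Y\chi_s\|_2\le Cs|Y|,\qquad c\,1_{\{|Z|\le c/s\}}\le k_s(e^Z)\le C\,1_{\{|Z|\le3/s\}}.
\end{equation}
These constants do not depend on the normalization of $dZ$.

The following is the usual construction of a quasicentral approximate unit \cite{Arv}, carried out uniformly over a compact set as in \cite{Kas}.

\begin{lemma}\label{partition}
Let $B\subset G$ be compact and $\varepsilon>0$. There are positive finite rank operators $e_j$ on $\cH_\pi$ with $\sum_je_j^2=1$ strongly and $\sum_j\|\al_g(e_j)-e_j\|\le\varepsilon$ for all $g\in B$.
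\end{lemma}
\begin{proof}
Let $p_m$ be finite rank projections increasing to $1$. The functions $g\mapsto\al_g(p_m)-p_m$ form a bounded sequence in $C(B,\mathcal K(\cH_\pi))$. It tends to $0$ weakly at each point of $B$, and hence weakly, by dominated convergence. By Mazur's lemma there are convex combinations $u_j$ of successive disjoint blocks of the $p_m$ such that the numbers $\varepsilon_j=\sup_{g\in B}\|\al_g(u_j)-u_j\|$ are as small as we wish. The $u_j$ increase to $1$. Put $u_0=0$ and $e_j=(u_j-u_{j-1})^{1/2}$. The inequality $\|x^{1/2}-y^{1/2}\|\le\|x-y\|^{1/2}$ for positive $x,y$ gives $\|\al_g(e_j)-e_j\|\le(\varepsilon_j+\varepsilon_{j-1})^{1/2}$, and the lemma follows.
\end{proof}

\end{document}
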